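\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Aut{\mathrm{Aut}}
\def\Rot{\mathsf{Rot}}
\def\Cro{\mathsf{Cap}}
\def\Mir{\mathsf{Mir}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cG{\mathcal{G}}
\def\ba{\bar\alpha}
\def\bb{\bar\beta}

\title{An Exact Enumeration of Polyhedra\\ and of Unlabelled Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exact enumeration of unlabelled planar graphs is known to reduce to a single series, the Walsh cycle index sum of 3-connected planar graphs. In this article we compute that series in closed form. It consists of three sums of logarithms, weighted by Euler's function, and five correction terms. All of them are built from six explicit algebraic series. The main new step is the enumeration of 3-connected maps with an \emph{orientation-reversing} symmetry.

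A first consequence is an explicit generating function for the combinatorial types of convex polyhedra, by vertices and edges, which answers a question going back to Steiner. A second is an explicit system of equations for the series counting \emph{unlabelled planar graphs}. Both families can therefore be counted exactly in polynomial time.
\end{abstract}

\section{Introduction}

In 1832 Steiner~\cite{Steiner} asked how many combinatorial types of convex polyhedra there are with a given number of faces. By Steinitz's theorem these types are the unlabelled 3-connected planar graphs, which we call \emph{polyhedra}. The companion problem of counting all planar graphs was put forward by Harary, and Tutte quotes it when announcing his theory of map enumeration~\cite{Tu62}.

That theory gives exact answers when symmetries are absent or restricted. Mullin and Schellenberg~\cite{MuSc} counted rooted polyhedra, and Gim\'enez and Noy~\cite{GiNo} obtained the series and the asymptotic number of labelled planar graphs. Following the quotient method of Liskovets~\cite{Li}, Walsh~\cite{Wa82c} and Fusy~\cite{Fu} counted 3-connected maps up to \emph{orientation-preserving} homeomorphisms. Wormald~\cite{Wo} took reflections into account for unrestricted planar maps, and Kang and Spr\"ussel~\cite{KaSp} described the symmetries of triangulations. On the asymptotic side, Bender and Wormald~\cite{BeWo} proved that almost all polyhedra are asymmetric, and Stufler~\cite{St} recently found the asymptotic number of unlabelled cubic planar graphs.

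The exact problems are harder, because every symmetry has to be counted. The published tables of polyhedra come from exhaustive generation~\cite{DuFe,BrMc}, and the existence of a polynomial-time counting method is raised in Pak's survey~\cite{Pak}. (Unpublished work of Wormald on unrooted maps of higher connectivity is sometimes mentioned, but we know of no published formula.) For planar graphs one needs more than the number of polyhedra. The grammar of Chapuy, Fusy, Kang and Shoilekova~\cite{CFKS}, like the equations of Walsh~\cite{Wa82b} and of Gagarin, Labelle, Leroux and Walsh~\cite{GLLW}, takes as input the \emph{Walsh series} $W$ of polyhedra. This series records the cycle structure of every automorphism on vertices and edges. The count of unlabelled polyhedra is singled out in~\cite{CFKS} as the remaining difficulty.

In this article we determine $W$ (Theorem~\ref{thm:main}). Our method extends the top-to-bottom extraction used in~\cite{CFKS} for the identity and in~\cite{Fu} for rotations. We count all maps with a given symmetry through their quotients, and then descend to 2-connected and 3-connected maps along the decomposition trees. The identity term is taken from~\cite{CFKS}. The rotation terms are essentially known, and we derive them again with the weights we need. The terms that reverse orientation are, to our knowledge, new. Reflections are the delicate case, because a mirror meets arbitrarily many cells and fixes an arbitrarily large part of each tree. Three variables attached to the mirror are transformed at every step, and we find a rational parametrization that follows all the steps at once.

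With $W$ known, we obtain an explicit system for unlabelled planar graphs, and a polynomial-time counting algorithm (Theorems~\ref{thm:planar} and~\ref{thm:poly}). We do not treat asymptotics here.

\vspace{.2cm}

\textbf{Outline.} Section~\ref{sec:prelim} recalls the Walsh series, the symmetries of the sphere and the classical map series. Section~\ref{sec:trees} describes the two tree decompositions in the presence of a symmetry. The expression of $W$ is stated in Section~\ref{sec:main}. It is proved in Section~\ref{sec:rot} for rotations and cross-caps, and in Section~\ref{sec:mirror} for mirrors. Section~\ref{sec:planar} applies it to planar graphs.

\section{Maps, symmetries and counting series}\label{sec:prelim}

\subsection{The Walsh series}
Let $\gamma$ be an automorphism of a graph. A cycle of $\gamma$ of length $k$ on the vertices has weight $a_k$. A cycle of length $k$ on the edges has weight $c_k$ if $\gamma^k$ reverses these edges, and $b_k$ otherwise. Let $\mathrm{wt}(\gamma)$ be the product of these weights. The Walsh series of polyhedra is
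\[
W=\sum_{G}\frac1{|\Aut\,G|}\sum_{\gamma\in\Aut\,G}\mathrm{wt}(\gamma),
\]
where $G$ ranges over unlabelled 3-connected planar graphs, which have at least four vertices.

\subsection{Maps and quadrangulations}
A \emph{map} is a connected graph with at least one edge embedded in the sphere. Loops and multiple edges are allowed, and isomorphisms may reverse the orientation. By Whitney's theorem, a polyhedron has a unique embedding, and its automorphisms are those of the corresponding map.

We represent a map by its \emph{quadrangulation} $Q$. The black vertices, white vertices, faces and edges of $Q$ correspond respectively to the vertices, faces, edges and corners of the map. All quadrangulations below are properly bicoloured, and isomorphisms preserve colours. The map is 2-connected if and only if $Q$ is simple. This convention includes the two maps with one edge, the link and the loop.

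\subsection{The three kinds of symmetry}
A periodic homeomorphism of the sphere is conjugate to an isometry~\cite{CoKo}. Hence a nontrivial cyclic group $\Gamma$ of automorphisms has one of the following \emph{types}.
\begin{itemize}
\item \emph{Rotation of order $k\geq2$.} The quotient is a sphere with two branch points, called \emph{poles}. The case $k=2$ is the \emph{half-turn}.
\item \emph{Cross-cap of order $2k$, $k\geq1$.} The generator is the rotation by $\pi/k$ composed with the reflection in the equator. The quotient is a projective plane, with one pole if $k\geq2$. The case $k=1$ is the \emph{antipodal} symmetry.
\item \emph{Mirror of order $2k$, $k$ odd.} The generator is the rotation by $2\pi/k$ composed with the reflection in the equator. The quotient is a disc, with one pole if $k\geq3$. The case $k=1$ is the \emph{reflection}.
\end{itemize}
A pole lies at a vertex, a face or an edge of the map. The last case requires $k=2$, and it gives a face of degree $2$ in $Q/\Gamma$.

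For a mirror, the boundary of the disc is a simple cycle with three kinds of \emph{steps}:
\begin{itemize}
\item black-black diagonals of faces of $Q$, which are edges of the map lying \emph{along} the mirror;
\item white-white diagonals, which correspond to edges \emph{across} the mirror;
\item edges of $Q$, whose number is even, say $2r$.
\end{itemize}
Conversely, each such quotient lifts to a unique pair $(Q,\Gamma)$ of the given type. Its automorphism group is $N(\Gamma)/\Gamma$, where $N(\Gamma)$ is the normalizer of $\Gamma$ in $\Aut\,Q$.

\subsection{Counting series}\label{sec:weights}
We give weight $x$ to each free orbit of vertices of the map, and weight $w$ to each free orbit of edges. A pole of the quotient has weight $t$, $1$ or $h$ according as it is a vertex, a face or an edge. For a mirror with $i$ black-black steps, $j$ white-white steps and $2r$ other steps, there is a further weight $u^iv^jg^r$. Such a boundary has $i+r$ black vertices.

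For a fixed type, the \emph{series} of a family of pairs $(Q,\Gamma)$ is
\[
\sum \frac{4}{|\Aut(Q/\Gamma)|}\cdot\text{weight}.
\]
Up to the factor $4$, this is the exponential series of quotients with labelled flags. So substitution of structures into orbits corresponds to composition of series. An orbit with a nontrivial stabilizer must receive structures invariant under that stabilizer.

We write $M$, $L$ and $K$ for the series of all maps, of 2-connected maps and of polyhedra. The variables $x,t$ are common to the three. The remaining variables are named
\[
(y_1,h_1,u_1,v_1,g_1)\text{ in }M,\qquad (y_2,h_2,u_2,v_2,g)\text{ in }L,\qquad (w,h,u,v,g)\text{ in }K .
\]
We work with formal power series over $\mathbb{Q}(x,t)$.

A cyclic group has $\varphi(|\Gamma|)$ generators, all of the same weight. Grouping automorphisms by the group they generate gives
\begin{equation}\label{eq:burnside}
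W=\sum_{\text{types}}\frac{\varphi(|\Gamma|)}{4|\Gamma|}\,K\Big|_{|\Gamma|},
\end{equation}
where the trivial group is included. Here $|_i$ denotes the substitution $x=a_i$, $w=b_i$, together with $u=a_kb_k$, $v=c_k$, $g=a_k$ when $i=2k$. The pole weights are $(t,h)=(a_1,c_1)$ for rotations and $(t,h)=(a_2,c_2)$ otherwise.

\subsection{Classical series}\label{sec:classical}
Define series $p,q$ without constant term, and two abbreviations, by
\begin{equation}\label{eq:pq}
xw=\frac{p(1-pq)}{1+q},\quad w=\frac{q(1-pq)}{1+p},\qquad \nu=(1+p)(1+q),\quad\kappa=\frac1{1+2p+2q}.
\end{equation}
The following facts, due to Tutte~\cite{Tu63}, to Mullin and Schellenberg~\cite{MuSc} and to Bouttier, Di Francesco and Guitter~\cite{BDG}, are collected in~\cite[Section 7]{CFKS}. The parameters used there are $\beta_1=\kappa p$, $\eta_1=p/(1+p)$ and $\gamma_1=p(1+q)/(1-pq)$, and symmetrically for the index $2$. Put
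\begin{equation}\label{eq:levels}
X:=xy_1=\kappa^2p(1+p),\quad Y:=y_1=\kappa^2q(1+q),\qquad m=\frac1{\kappa\nu},\qquad y_2=m^2y_1 .
\end{equation}
\begin{itemize}
\item Rooted maps, with weight $x$ per non-root vertex and $y_1$ per edge, have series $m-1$.
\item A \emph{network} is a rooted 2-connected map with at least two edges, with its root edge deleted. With weight $x$ per inner vertex and $y_2$ per edge, networks have series $w=y_2+S+P+H$. Here $S,P,H$ count series, parallel and polyhedral networks, and
\[
w-S=\frac{w}{1+xw},\qquad w-P=\frac w{1+w}.
\]
\item Consider maps on the oriented sphere with an ordered pair of distinct marked cells. Give weight $x$ to unmarked vertices and $y_1$ to edges, and divide by the number of automorphisms. When the marks are two vertices, a vertex and a face, or two faces, the series are respectively
\begin{equation}\label{eq:twopoint}
\log\frac{1+p+q}{1+p},\qquad\log\frac{1}{\kappa(1+p+q)},\qquad\log\frac{1+p+q}{1+q}.
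\end{equation}
The first two are the mobile series $T_\circ/x$ and $T_\bullet$ of~\cite{CFKS}. The third follows by duality.
\end{itemize}

\section{Tree decompositions in the presence of a symmetry}\label{sec:trees}

An automorphism of a finite tree either fixes a nonempty subtree and flips no edge, or fixes no node and flips one edge. In both cases
\begin{equation}\label{eq:diss}
1=\#\{\text{fixed nodes}\}-\#\{\text{edges with both ends fixed}\}+\#\{\text{flipped edges}\}.
\end{equation}
This is the form of the dissymmetry theorem that we use.

\subsection{Decomposing a map into 2-connected ones}\label{sec:blocks}
A \emph{bundle} is the set of all edges of $Q$ between two adjacent vertices. A bundle of $i\geq1$ edges cuts the sphere into $i$ \emph{sectors}. Cut $Q$ along all bundles with $i\geq2$, and close each resulting hole into a single edge. The \emph{pieces} obtained are the simple quadrangulations of the blocks of the map.

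Join each piece to the bundle of each of its edges. By the Jordan curve theorem this gives a tree, and no edge of this tree can be flipped. Seen from one piece, $Q$ is obtained by replacing each edge with a \emph{filling}, that is, a possibly empty sequence of sectors. Fillings have series $m$, so sectors have series $1-1/m$.

A nontrivial symmetry that fixes an edge of this tree fixes an edge of a piece pointwise. It is therefore a reflection. For all other types, exactly one node is fixed. If that node is a bundle, its two vertices are fixed, so $\Gamma$ is a rotation with a black pole and a white pole.

For rotations and cross-caps, the number of edges of $Q/\Gamma$ is twice its number of quadrangles plus its number of digons. With $y_2=m^2y_1$ and $h_2=mh_1$ we thus have
\begin{equation}\label{eq:ML}
M=L+2t\log m\quad\text{(rotations)},\qquad M=L\quad\text{(cross-caps)}.
\end{equation}
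The term $\log m$ counts cycles of sectors. Mirrors are treated in Section~\ref{sec:mirror}.

\subsection{Decomposing a 2-connected map into 3-connected ones}\label{sec:rmt}
A 2-connected map with at least three edges decomposes canonically into a tree of \emph{bricks} glued along virtual edges, the RMT-tree of~\cite{CFKS}. A brick is a ring with at least three edges, a multi-edge with at least three edges, or a polyhedron. No two rings and no two multi-edges are adjacent. Each virtual edge corresponds to a 4-cycle of $Q$.

An involution can fix an edge in three ways: as the pole of a half-turn, along a mirror, or across a mirror. From now on $h,u,v$ denote the series of networks having these three symmetries, weighted by the variables of $L$, with the ends of the root unweighted. Marking a fixed edge and setting aside the link and the loop gives
\begin{equation}\label{eq:nets}
\frac{\partial L_{\rm half}}{\partial h_2}=2(t+x+xh),\qquad
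\frac{\partial L_{\rm ref}}{\partial u_2}=2(1+g+u),\qquad
\frac{\partial L_{\rm ref}}{\partial v_2}=2(x+g+xv).
\end{equation}
The factor $2$ arises because the four rootings of the marked edge form two orbits.

\begin{lemma}\label{lem:LK}
Evaluate $K$ at the network series $w,h,u,v$. If $|\Gamma|\geq3$, then $L-K$ equals
\begin{align*}
&\log(1+xw)+t^2\log(1+w)&&\text{for a rotation,}\\
&\log(1+xw)+t\log(1+w)&&\text{for a cross-cap,}\\
&2\log(1+u)+2t\log(1+v)&&\text{for a mirror.}
\end{align*}
For the three involutions,
\begin{align*}
L_{\rm ant}-K_{\rm ant}={}&\log(1+xw)+x\log(1+w)-xw,\\
L_{\rm half}-K_{\rm half}={}&\log(1+xw)+t^2\log(1+w)+2h_2(t+x+xh)-xh^2\\
&+w\Big(\frac{(t+xh)^2}{1+xw}+\frac{x(1+h)^2}{1+w}-t^2-x\Big),\\
L_{\rm ref}-K_{\rm ref}={}&2\log(1+u)+2x\log(1+v)+2u_2(1+g+u)+2v_2(x+g+xv)\\
&-2u-2xv+w\Big(\frac{(g+u)^2}{1+w}+\frac{(g+xv)^2}{1+xw}-g^2\Big).
\end{align*}
\end{lemma}

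\begin{proof}
We sum~\eqref{eq:diss} over all maps with at least three edges, and add the smaller maps. A map with a marked fixed brick is obtained from that brick by substituting networks for its edge orbits. These networks are non-series for a ring and non-parallel for a multi-edge. The group acts on the brick with the same type, so polyhedral bricks contribute $K$.

\emph{Rings turned by $\Gamma$.} Suppose that the generator preserves the cyclic order of a ring, and that there are $j$ edge orbits. The poles, if any, are faces. The quotient has $2j$ automorphisms for a mirror and $4j$ otherwise. Non-series networks along a mirror have series $u/(1+u)$. Summing over $j\geq1$ gives $2\log(1+u)$ for a mirror and $\log(1+xw)$ otherwise. Dually, multi-edges give $2\log(1+v)$ or $\log(1+w)$, multiplied by the weight of their two vertices.

The stabilizer of a 4-cycle of $Q$ is a subgroup of $(\mathbb{Z}/2)^3$, and so is the automorphism group of a 2-connected map with at most two edges. An automorphism that reverses the cyclic order of a ring or multi-edge is an involution. So for $|\Gamma|\geq3$ there is no other contribution.

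Assume now that $|\Gamma|=2$. For each kind of fixed edge, let $n$ be the series of symmetric networks, $n_2$ the weight of a single edge, and $e$ the weight of the two ends. Let $S_*$ and $P_*$ count the symmetric series and parallel networks. Then:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccccc}
&n&n_2&e&S_*&P_*\\ \hline
\text{pole}&h&h_2&x&w(t+xh)/(1+xw)&w(1+h)/(1+w)\\
\text{along}&u&u_2&1&u^2/(1+u)&w(g+u)/(1+w)\\
\text{across}&v&v_2&x&w(g+xv)/(1+xw)&v^2/(1+v)
\end{array}
\]
Indeed, the two entries with a square count sequences of at least two symmetric components. In the other four cases the sequence is reversed, so it consists of a nonempty half, counted by $w$, and a centre. The centre is a vertex, a face or a symmetric component. For instance $S_*=w(t+x(h-S_*))$ in the first row. In each of these four cases, the series of centres is the entry divided by $w$.

\emph{Reversed rings and multi-edges.} These consist of two centres and a nonempty half. For the half-turn they contribute $(S_*^2+xP_*^2)/w$, with the entries of the first row. For the reflection they contribute $P_*^2/w$ from the second row and $S_*^2/w$ from the third.

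\emph{Virtual edges with both bricks fixed.} The two sides are symmetric networks other than a single edge. They are not both series and not both parallel. Each kind of fixed edge therefore contributes $-e\big((n-n_2)^2-S_*^2-P_*^2\big)$.

\emph{Small maps with all edges fixed.} The double edge contributes $en_2^2$ for each kind. The link and the loop contribute $2h_2(t+x)$ for the half-turn, and $2u_2(1+g)+2v_2(x+g)$ for the reflection.

\emph{Exchanged sides.} Four involutions exchange the two sides of a 4-cycle. They are two half-turns, the antipodal symmetry and a reflection, and the cycle has respective weights $t^2,x,x,g^2$. A flipped virtual edge joins two polyhedra. So flipped edges, together with the double edge, contribute this weight times $H+y_2$. However, the sums above included rings and multi-edges with only two edges, exchanged by $\Gamma$. These contributed the same weight times $(w-S)+(w-P)$ and must be removed. The net correction is $-w$ times the weight.

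Finally, for the reflection we must remove the terms $j=1,2$ from the two logarithms. With $r=u/(1+u)$ and $S_*=u-r$, one has $-2r-r^2+S_*^2=u^2-2u$, and likewise for $v$. Adding all the contributions gives the formulas.
\end{proof}

\section{Expression for the Walsh series of polyhedra}\label{sec:main}

Besides $p$ and $q$, we need four algebraic series. The first is the series $\chi=1+pq\chi^2$. The others are $\alpha,\beta,\lambda$, with constant terms $0,0,1$. They are specified by
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
1+u&=\frac{(1+p)\big((1+q)\lambda\bb+pq\beta\big)}{AB},\\
1+v&=\frac{(1+q)\big((1+p)\lambda\ba+pq\alpha\big)}{AB},\\
wg&=\frac{(1-pq)\lambda^2\Delta}{AB},
\end{aligned}\right.
\end{equation}
where $\ba=1-\alpha$, $\bb=1-\beta$ and
\begin{equation}\label{eq:abbr}
A=p+\lambda\bb,\quad B=q+\lambda\ba,\quad \sigma=1-\lambda(1-\alpha\beta),\quad
\Delta=\sigma\ba\bb-p\beta\ba^2-q\alpha\bb^2 .
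\end{equation}
At $p=q=0$ the right-hand sides of~\eqref{eq:system} are $1/(\lambda\ba)$, $1/(\lambda\bb)$ and $\sigma$. Their Jacobian at $(0,0,1)$ is $-1$, so the solution exists and is unique.

Define three logarithmic series,
\begin{align*}
\Rot(t)&=t^2\log\frac{1+p+q}{(1+p)(1+w)}+2t\log\frac{\nu}{1+p+q}+\log\frac{1+p+q}{(1+q)(1+xw)},\\
\Cro(t)&=t\log\frac{\chi(1+p)(1+q\chi)}{(1+w)(1+p\chi)}+\log\frac{\chi(1+q)(1+p\chi)}{(1+xw)(1+q\chi)},\\
\Mir(t)&=2t\log\frac{1+p}{(1+v)A}+2\log\frac{1+q}{(1+u)B},
\end{align*}
and five algebraic corrections,
\begin{align*}
E_{\rm id}&=-\frac{xpq}{\nu}\Big(2+p+q+p^2+q^2-pq+\frac{p^2q^2}2\Big),\\
E_{\rm half}(t,h)&=x\Big(\frac{(h-wt)^2}{1+xw}+\frac{(h-w)^2}{1+w}-h^2-\frac{(h-pt/x-q)^2}{\nu}\Big),\\
E_{\rm ant}&=xw-\frac{p\chi(1+2p+2q)}{1+q},\\
E_{\rm four}(t,h)&=\frac{2p\chi\,(h-pt/x-q)}{1+q},\\
E_{\rm ref}&=\frac{\sigma^2-2(1+p+q)\sigma-2pq\alpha\beta}{q(1+q)}+2(g+u+xv)\\
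&\qquad+w\Big(g^2-\frac{(g+u)^2}{1+w}-\frac{(g+xv)^2}{1+xw}\Big).
\end{align*}

\begin{theorem}\label{thm:main}
With the substitutions $|_i$ of Section~\ref{sec:weights}, the Walsh series of polyhedra is
\begin{align*}
W={}&\sum_{k\geq1}\frac{\varphi(k)}{4k}\Rot(a_1)\Big|_k
+\sum_{k\geq1}\frac{\varphi(2k)}{8k}\Cro(a_2)\Big|_{2k}
+\sum_{k\ \rm odd}\frac{\varphi(k)}{8k}\Mir(a_2)\Big|_{2k}\\
&+\frac14E_{\rm id}\Big|_1+\frac18\big(E_{\rm half}(a_1,c_1)+E_{\rm ant}+E_{\rm ref}\big)\Big|_2+\frac18E_{\rm four}(a_2,c_2)\Big|_4 .
\end{align*}
In particular, the number of combinatorial types of convex polyhedra with $n$ vertices and $e$ edges is the coefficient of $z^ny^e$ in this expression at $a_k=z^k$, $b_k=c_k=y^k$.
\end{theorem}

The second statement follows from the first by Burnside's lemma. By~\eqref{eq:burnside}, the first amounts to computing $K$ for each type. For the trivial group, $K$ is four times the series $G_3(x,w)$ of labelled polyhedra. This series is given in the final proposition of~\cite{CFKS}, and in terms of $p,q$ it reads $4G_3=\Rot(x)+E_{\rm id}$. The other types are covered by Propositions~\ref{prop:rot}, \ref{prop:cap} and~\ref{prop:mir}.

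As an illustration, the series $K$ for the identity, the rotation of order $3$, the half-turn, the reflection and the cross-cap of order $4$ contain respectively the terms $x^4w^6/6$, $2txw^2$, $x^2w^2h^2$, $2xw^2uvg$ and $2xwh$. They add up in $W$ to
\[
\tfrac1{24}\big(a_1^4b_1^6+8a_1a_3b_3^2+3a_2^2b_2^2c_1^2+6a_1^2a_2b_1b_2^2c_1+6a_4b_4c_2\big),
\]
which is the contribution of the tetrahedron. At $x=1$ one finds $\Cro(1)+E_{\rm ant}=w^6/3+O(w^7)$. This first term accounts for the central symmetries of the cube and the octahedron.

\section{Rotations and cross-caps}\label{sec:rot}

\subsection{Quadrangulations with a boundary}
Let $F_\ell(X,Y)$ count bicoloured plane maps with quadrangular inner faces and an outer face of degree $2\ell$, rooted at a black outer corner. The boundary need not be simple. Black and white vertices have weights $X$ and $Y$. Such a map with $f$ inner faces has $f+\ell+1$ vertices. Put
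\[
F(z)=\sum_{\ell\geq1}F_\ell z^\ell,\qquad \psi(z)=\sum_{\ell\geq1}F_\ell\frac{z^\ell}{\ell},\qquad j=\kappa z(p+j)(q+j).
\]
These series are classical (see~\cite{BDG,FuGu}). We include a short proof of the form we need.

\begin{lemma}\label{lem:boundary}
We have $F=\kappa^2j(1-j)$ and
\[
\psi=X\log(1+j/p)+Y\log(1+j/q)+\kappa^2\big(j^2/2-(1+p+q)j\big).
\]
Moreover $\partial_X\psi=\log(1+j/p)$ and $\partial_Y\psi=\log(1+j/q)$.
\end{lemma}

\begin{proof}
Deleting the root edge gives $F=z(X+F)(Y+F)+F/z-F_1$. This equation determines $F$ from $F_1=XYm=\kappa^3pq$. For the proposed value of $F$ we have
\begin{equation}\label{eq:factor}
X+F=\kappa^2(p+j)(1+p-j),\qquad Y+F=\kappa^2(q+j)(1+q-j),
\end{equation}
and the equation becomes the identity
\[
(1+2p+2q)j(1-j)=j(1+p-j)(1+q-j)+(1-j)(p+j)(q+j)-pq .
\]

Now take $(\hat p,\hat q,\hat\jmath)=\kappa\cdot(p,q,j)$ as independent variables. Then $\kappa=1-2\hat p-2\hat q$ and $z=\hat\jmath/((\hat p+\hat\jmath)(\hat q+\hat\jmath))$. Using~\eqref{eq:factor}, the differential of the proposed value of $\psi$ is
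\[
\log(1+j/p)\,dX+\log(1+j/q)\,dY+F\cdot\Big(\frac{d\hat\jmath}{\hat\jmath}-\frac{d\hat p+d\hat\jmath}{\hat p+\hat\jmath}-\frac{d\hat q+d\hat\jmath}{\hat q+\hat\jmath}\Big).
\]
The last term is $F\,dz/z$. Since the proposed value vanishes at $z=0$, all the claims follow.
\end{proof}

\subsection{Rotations}
\begin{proposition}\label{prop:rot}
For a rotation of order $k\geq3$ we have $K=\Rot(t)$. For the half-turn, $K=\Rot(t)+E_{\rm half}(t,h)$.
\end{proposition}

\begin{proof}
The factor $4$ in the definition of $M$ amounts to orienting the quotient and ordering its poles. So quotients without digons are counted by~\eqref{eq:twopoint}. By~\eqref{eq:ML}, the part of $L$ free of $h_2$ is
\[
L_0=\Rot(t)+\log(1+xw)+t^2\log(1+w).
\]
Lemma~\ref{lem:LK} now settles the case $k\geq3$.

Lemma~\ref{lem:boundary} gives $\partial_XF_1=\kappa q$ and $\partial_YF_1=\kappa p$. Hence quotients with a digon and a black pole have series $\kappa q/y_1=m(1+p)$. Those with a digon and a white pole have series $\kappa p/y_1=mx(1+q)$. A second digon is created by opening an edge, and a quotient with one digon and $i$ vertices has $2i-3$ edges. So quotients with two digons have series
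\[
2mx(1+p)+2mx(1+q)-3mx=m^2x\nu .
\]
Therefore
\[
L_{\rm half}=L_0+2h_2\big((1+p)t+x(1+q)\big)+x\nu h_2^2,
\]
and~\eqref{eq:nets} gives
\begin{equation}\label{eq:h}
h=pt/x+q+\nu h_2 .
\end{equation}
By Lemma~\ref{lem:LK},
\[
K_{\rm half}=\Rot(t)-x\nu h_2^2+xh^2+w\Big(t^2+x-\frac{(t+xh)^2}{1+xw}-\frac{x(1+h)^2}{1+w}\Big).
\]
Eliminating $h_2$ by~\eqref{eq:h} gives the stated expression.
\end{proof}

\subsection{Cross-caps}
Let $N(X,Y)$ count quadrangulations of the projective plane, with vertex weights $X,Y$ and with the factor $4/|\Aut|$. Let $\vec N$ count those rooted at a side of an edge. A quadrangulation with $f$ faces has $4f$ such sides and $f+1$ vertices, so
\[
\vec N=(X\partial_X+Y\partial_Y-1)N .
\]
The rooted series is known~\cite{BCR,ArGi}, but we need $N$ as well.

\begin{lemma}\label{lem:proj}
We have $\vec N=\kappa pq\chi$ and
\[
\partial_XN=\log\frac{\chi(1+p)(1+q\chi)}{1+p\chi},\qquad
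\partial_YN=\log\frac{\chi(1+q)(1+p\chi)}{1+q\chi}.
\]
\end{lemma}

\begin{proof}
Let $\widetilde F(z)$ be the analogue of $F(z)$ on the projective plane, with an oriented root corner. Then $[z]\widetilde F=\vec N$. The root edge is a bridge, or borders an inner face, or is a twisted edge added to the outer face of a plane map. Hence
\[
\widetilde F=z(X+Y+2F)\widetilde F+(\widetilde F/z-\vec N)+z^2F'(z).
\]
The coefficient of $z^\ell$ in $F$ or $\widetilde F$ has valuation at least $\ell$ in $X,Y$. So we may substitute $z=1/(\kappa(1+p+q))$. Then $j(1-j)=pq$, that is, $j=pq\chi$. Also $z(X+Y+2F)=\kappa(p+q)=1-1/z$, so the terms in $\widetilde F$ cancel. What remains is
\[
\vec N=z^2F'(z)=\kappa\,\frac{1-2j}{pq/j^2-1}=\kappa j .
\]

Call $\ell_X,\ell_Y$ the two logarithms in the statement. Put $r=p\chi$, $s=q\chi$ and $d=1+2r+2s+rs$. Then
\[
X=\frac{r(1+r+rs)}{d^2},\qquad \ell_X=\log\frac{(1+s)(1+r+rs)}{1+r},\qquad \vec N=\frac{rs}d,
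\]
and $Y,\ell_Y$ are obtained by exchanging $r$ and $s$. Both $X\partial_s\ell_X+Y\partial_s\ell_Y$ and $\partial_s\vec N$ equal $r(1+2r)/d^2$, and symmetrically for $\partial_r$. So the series $N^*=X\ell_X+Y\ell_Y-\vec N$ has partial derivatives $\ell_X$ and $\ell_Y$. It follows that $(X\partial_X+Y\partial_Y-1)N^*=\vec N$. Neither $N$ nor $N^*$ has linear terms, so they are equal.
\end{proof}

\begin{proposition}\label{prop:cap}
For a cross-cap of order at least $6$ we have $K=\Cro(t)$. For order $4$, $K=\Cro(t)+E_{\rm four}(t,h)$. For the antipodal symmetry, $K=\Cro(x)+E_{\rm ant}$.
\end{proposition}

\begin{proof}
Recall that $M=L$. Quotients with a black or white pole contribute $t\,\partial_XN+\partial_YN$. Subtracting the terms of Lemma~\ref{lem:LK} leaves $\Cro(t)$.

For order $4$ the pole may also be a digon, which has two rootings. These quotients contribute $2h_1\vec N/y_1=2p\chi\nu h_2/(1+q)$. By~\eqref{eq:h} this equals $E_{\rm four}(t,h)$.

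For the antipodal symmetry, $M=N/y_1=x\,\partial_XN+\partial_YN-\vec N/y_1$, and Lemma~\ref{lem:LK} gives the result.
\end{proof}

\section{Mirrors}\label{sec:mirror}

This section is devoted to the last case of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:mir}
For a mirror of order at least $6$ we have $K=\Mir(t)$. For the reflection, $K=\Mir(x)+E_{\rm ref}$.
\end{proposition}

We first enlarge the family of quotient discs to one that Lemma~\ref{lem:boundary} can count. We then describe the changes of variables that lead down to polyhedra, and finally we solve them. In this section discs are oriented and weighted by $1/|\Aut|$. Their series are thus half of those in Section~\ref{sec:weights}.

\subsection{From marked boundaries to quotient discs}
Delete the diagonal steps from a quotient disc. The result is a plane quadrangulation with a boundary. Mark the outer corners through which the mirror passed. Then:
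\begin{enumerate}
\item[(i)] no two consecutive outer corners are unmarked;
\item[(ii)] each vertex has at most one marked corner.
\end{enumerate}
Conversely, given (i) and (ii), draw a diagonal over each unmarked corner. The new boundary visits no vertex twice. So we obtain a quotient disc, except for the single edge with both corners marked. We keep this \emph{degenerate disc}, of weight $g_1$, and put
\[
\Phi_1=\tfrac12M_{\rm ref}+g_1,\qquad \Phi_2=\tfrac12L_{\rm ref}.
\]

Let $\Phi_0$ count the marked quadrangulations that satisfy (i) only. Here \emph{every} black vertex has weight $x$, inner faces have weight $y_1$, and the steps have weights $u_0,v_0,g_0$ as before. Group each black outer corner with the white corner that follows it. A marking becomes a cyclic word in the letters $u_0,v_0,g_0$, according as the white corner, the black corner or neither is unmarked. Condition (i) forbids the factor $u_0v_0$. The nonzero eigenvalues of the transfer matrix have sum $u_0+v_0+g_0$ and product $u_0v_0$. Hence
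\begin{equation}\label{eq:Phi0}
\Phi_0=\frac{\psi(z_+)+\psi(z_-)}{y_1},\qquad z_++z_-=\frac{u_0+v_0+g_0}{y_1},\qquad z_+z_-=\frac{u_0v_0}{y_1^2}.
\end{equation}
Define
\[
\cU=u_0\frac{\partial\Phi_0}{\partial u_0},\quad \cV=v_0\frac{\partial\Phi_0}{\partial v_0},\quad \cG=g_0\frac{\partial\Phi_0}{\partial g_0},\qquad \xi=x+\cU+\cG,\quad\omega=1+\cV+\cG .
\]

Split each vertex at its marked corners. An object counted by $\Phi_0$ becomes a tree of discs, possibly degenerate, glued at marked vertices. Seen from one disc, a black boundary vertex together with everything attached to it has series $\xi$. A white one has series $\omega$. The change of variables is therefore
\begin{equation}\label{eq:01}
u_1=u_0\xi,\qquad v_1=v_0\omega,\qquad g_1=g_0\xi\omega .
\end{equation}
The discs around a marked vertex form a cycle. So objects with a distinguished marked vertex have series $x\log(\xi/x)$ if it is black, and $\log\omega$ if it is white. Counting nodes minus edges in the tree gives
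\begin{equation}\label{eq:Phi01}
\Phi_0=\Phi_1+x\log(\xi/x)+\log\omega-\cU-\cV-2\cG .
\end{equation}
Each step lies in exactly one disc. Hence $\cU,\cV,\cG$ also equal $u_1\partial_{u_1}\Phi_1$, $v_1\partial_{v_1}\Phi_1$ and $g_1\partial_{g_1}\Phi_1$.

A vertex with no marked corner also lies in exactly one disc, in its interior. So discs with a pole are counted by pointing an arbitrary vertex and subtracting the cases where it is marked. Write $j_\pm=j(z_\pm)$. For mirrors of order at least $6$, Lemma~\ref{lem:boundary} gives
\begin{equation}\label{eq:pointed}
\tfrac12M=t\log\frac{x(1+j_+/p)(1+j_-/p)}{\xi}+\log\frac{(1+j_+/q)(1+j_-/q)}{\omega}.
\end{equation}

\subsection{From quotient discs to 2-connected maps and networks}
We use the tree of Section~\ref{sec:blocks}, and give weight $d=\sqrt{g_1}$ to each edge of $Q$ on the mirror. In a fixed piece, such an edge receives a symmetric filling. Symmetric fillings are obtained by opening a symmetric quadrangulation along an edge of its mirror. Their series is $\delta=\cG/d$, where the degenerate disc supplies the empty filling.

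A quotient disc with $f$ quadrangles, $i$ diagonals and $2r$ boundary edges has $2f+i-r$ inner edges. Each of these receives an arbitrary filling. The change of variables is thus $y_2=m^2y_1$ and
\begin{equation}\label{eq:12}
u_2=mu_1,\qquad v_2=mv_1,\qquad g=\frac{\delta^2}{m}=\frac{\cG^2}{mg_1}.
\end{equation}
A mirror of order at least $6$ fixes exactly one node, which is a piece. So $M=L$ for these types.

For the reflection, let $s$ be the series of symmetric sectors. A symmetric filling consists of a half and a centre, and the centre is an edge or a symmetric sector. Hence $\delta=m(d+s)$. A fixed bundle has one half and two centres, so fixed bundles have series $m(d+s)^2=g$. This count includes the degenerate disc. A fixed edge of the tree is a symmetric sector facing a symmetric filling. With the two orientations, these have series $2s\delta=2(g-\cG)$. By~\eqref{eq:diss},
\begin{equation}\label{eq:Phi12}
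\Phi_1=\Phi_2-g+2\cG .
\end{equation}

Each fixed face of $Q$ lies in exactly one piece, and that piece is fixed. Hence $\cU=u_2\partial_{u_2}\Phi_2$ and $\cV=v_2\partial_{v_2}\Phi_2$. Then~\eqref{eq:nets} gives the last change of variables:
\begin{equation}\label{eq:23}
u_2(1+g+u)=\cU,\qquad v_2(x+g+xv)=\cV .
\end{equation}

\subsection{Solving the changes of variables}
Define $\sigma$ and $\theta$ by $j_++j_-=\sigma$ and $j_+j_-=pq\theta$. Put
\[
\Pi_\bullet=\frac{(p+j_+)(p+j_-)}p=p+\sigma+q\theta,\qquad
\Pi_\circ=\frac{(q+j_+)(q+j_-)}q=q+\sigma+p\theta .
\]
From $\kappa z=j/((p+j)(q+j))$ we obtain
\begin{equation}\label{eq:sym}
\kappa(z_++z_-)=\frac{\sigma(1+\theta)+2(p+q)\theta}{\Pi_\bullet\Pi_\circ},\quad
\kappa^2z_+z_-=\frac{\theta}{\Pi_\bullet\Pi_\circ},\quad
\kappa\,\frac{z_+-z_-}{j_+-j_-}=\frac{1-\theta}{\Pi_\bullet\Pi_\circ}.
\end{equation}
Now set
\[
\alpha=\frac{\kappa\Pi_\bullet u_0}{y_1},\qquad \beta=\frac{\kappa\Pi_\circ v_0}{y_1},\qquad \lambda=\frac{1-\sigma}{1-\theta},\qquad \varepsilon=\frac{\kappa^2}{y_1}=\frac1{q(1+q)} .
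\]
The first three are power series in $y_1,u_0,v_0,g_0$ with constant terms $0,0,1$. We show that they satisfy~\eqref{eq:system}.

Compare~\eqref{eq:sym} with~\eqref{eq:Phi0}. The product $z_+z_-$ gives $\theta=\alpha\beta$, so $\sigma$ agrees with~\eqref{eq:abbr}. The sum $z_++z_-$ gives
\[
\frac{\kappa\Pi_\bullet\Pi_\circ g_0}{y_1}=\sigma(1+\theta)+2(p+q)\theta-\alpha\Pi_\circ-\beta\Pi_\bullet=\Delta .
\]
Write $[f]=(f(z_+)-f(z_-))/(z_+-z_-)$. Differentiating~\eqref{eq:Phi0} gives
\[
\cG=\frac{g_0}{y_1^2}[F],\qquad \xi=\frac1{y_1}\Big[\Big(z-\frac{v_0}{y_1}\Big)(X+F)\Big].
\]
We know that $F=\kappa^2j(1-j)$, and~\eqref{eq:factor} gives $z(X+F)=\kappa j(1+p-j)/(q+j)$. So the last formula of~\eqref{eq:sym} yields
\[
[F]=\kappa^3\lambda\Pi_\bullet\Pi_\circ,\qquad [z(X+F)]=\kappa^2\Pi_\bullet(p+\lambda).
\]
With the symmetric computation for $\omega$, we find
\begin{equation}\label{eq:xi}
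\cG=\varepsilon\lambda\Delta,\qquad\xi=\varepsilon\Pi_\bullet A,\qquad\omega=\varepsilon\Pi_\circ B .
\end{equation}
Equations~\eqref{eq:01} and~\eqref{eq:12} then become
\[
u_2=\frac{\alpha A}{\nu},\qquad v_2=\frac{\beta B}\nu,\qquad g=\frac{\varepsilon\nu\lambda^2\Delta}{AB}.
\]
Since $w\varepsilon\nu=1-pq$, the last of these is the third equation of~\eqref{eq:system}.

Next, $x=\varepsilon p(1+p)$, so
\[
\cU=\xi-x-\cG=\varepsilon\alpha\Theta,\qquad\text{where }\ \Theta=\lambda\big((q+\sigma)\bb-p\beta\ba\big)+pq\beta .
\]
Expanding, and using $\sigma+\lambda(1-\alpha\beta)=1$, we get
\[
B\Theta-\lambda^2\Delta=q\big(\lambda^2\bb(1-\alpha\beta)+\lambda\bb(q+\sigma)+pq\beta\big)=q\big((1+q)\lambda\bb+pq\beta\big).
\]
By~\eqref{eq:23} we have $1+u=\varepsilon\nu(B\Theta-\lambda^2\Delta)/(AB)$. Since $\varepsilon\nu q=1+p$, this is the first equation of~\eqref{eq:system}. The second follows by exchanging the colours, using $\varepsilon\nu p=x(1+q)$.

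The change of variables $(y_1,u_0,v_0,g_0)\mapsto(w,u,v,g)$ has linear part $\mathrm{diag}(1,x,1,x)$, so it is invertible. Thus $\alpha,\beta,\lambda$ are the series of Section~\ref{sec:main}, and our identities hold with $w,u,v,g$ as independent variables.

\begin{proof}[Proof of Proposition~\ref{prop:mir}]
By~\eqref{eq:xi}, the two logarithms in~\eqref{eq:pointed} are $\log((1+p)/A)$ and $\log((1+q)/B)$. For order at least $6$ we have $M=L$, and Lemma~\ref{lem:LK} gives $K=\Mir(t)$.

For the reflection, combine~\eqref{eq:Phi0}, \eqref{eq:Phi01}, \eqref{eq:Phi12} and Lemma~\ref{lem:boundary}:
\begin{align*}
\Phi_2-\cU-\cV&=\Phi_0-x\log(\xi/x)-\log\omega+g\\
&=x\log\frac{1+p}A+\log\frac{1+q}B+\varepsilon\Big(\frac{\sigma^2}2-pq\alpha\beta-(1+p+q)\sigma\Big)+g .
\end{align*}
By~\eqref{eq:23}, the terms containing $u_2$ and $v_2$ in Lemma~\ref{lem:LK} add up to $2\cU+2\cV$. That lemma therefore gives $K_{\rm ref}=\Mir(x)+E_{\rm ref}$.
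\end{proof}

\noindent Together with~\eqref{eq:burnside}, Propositions~\ref{prop:rot}, \ref{prop:cap} and~\ref{prop:mir} prove Theorem~\ref{thm:main}.

\section{Application: counting unlabelled planar graphs}\label{sec:planar}

We now insert $W$ into the grammar of~\cite{CFKS} for simple graphs. The translation into equations follows~\cite{Wa82b,GLLW}. What is new is that its terminal series is known.

\subsection{The equation system}
In this section all structures are unlabelled and not embedded, and all series are ordinary. The variable $z$ marks vertices and $y$ marks edges. For a series $f$, write $f_k=f(z^k,y^k)$.

Let $V$ count vertex-pointed connected planar graphs. A vertex is \emph{decorated} if such a graph is attached to it. Let $D,S,P,H$ now count all, series, parallel and polyhedral planar networks with decorated inner vertices. A bar indicates the networks that are isomorphic to their reverse. The series $W$ and its partial derivatives are evaluated at
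\[
a_k=V_k,\qquad b_k=D_k,\qquad c_k=\bar D_k .
\]
We use the abbreviations
\begin{gather*}
U=S+H,\qquad P=D-y-U,\qquad T=D-S,\\
J=(y+P)(1-U)-SH-\tfrac12(U^2+H^2)-\tfrac12(U_2-H_2).
\end{gather*}
The series $\bar U,\bar P,\bar T,\bar J$ are defined in the same way from the barred series, except that the term $U_2-H_2$ stays unbarred.

\begin{theorem}\label{thm:planar}
Let $W$ be the series of Theorem~\ref{thm:main}. The series $G(z,y)$ of unlabelled planar graphs and the series $C(z,y)$ of connected ones are determined by the following system.

\smallskip\noindent{\rm (1) Networks.}
\begin{align*}
H&=\frac2{a_1^2}\frac{\partial W}{\partial b_1},&
\bar H&=\frac2{a_2}\frac{\partial W}{\partial c_1},\\
S&=TVD,& \bar S&=D_2(V+V_2\bar T),\\
1+D&=(1+y)\exp\sum_{k\geq1}\frac{U_k}k,&
1+\bar D&=(1+y)\exp\Big(\sum_{k\ \rm odd}\frac{\bar U_k}k+\sum_{k\ \rm even}\frac{U_k}k\Big).
\end{align*}
{\rm (2) Blocks.}
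\begin{align*}
\mathcal B'={}&\frac{\partial W}{\partial a_1}+VJ+\frac{V^2T^2D+V_2D_2(\bar T+VT_2)}2,\\
\mathcal B={}&W+\frac{V^2J+V_2\bar J}2+\sum_{k\geq1}\frac{\varphi(k)}{2k}\log(1+V_kD_k)\\
&-\frac{VT}2-\frac{V^2T^2+V_2T_2}4+\frac{V_2D_2}4\big(V^2T_2+2V\bar T+V_2\bar T^2\big).
\end{align*}
{\rm (3) Connected and general graphs.}
\[
V=z\exp\sum_{k\geq1}\frac{\mathcal B'_k}k,\qquad C=V+\mathcal B-V\mathcal B',\qquad G=\exp\sum_{k\geq1}\frac{C_k}k .
\]
\end{theorem}

\begin{proof}
By Burnside's lemma, the evaluated series $W$ counts polyhedra with decorated vertices and with edges replaced by networks. Likewise $\partial W/\partial a_1$ counts those with one distinguished undecorated vertex. Distinguishing an edge that is preserved, or reversed, gives $H$ and $\bar H$.

A series network starts with a non-series component. A symmetric one consists of a half and a centre. An arbitrary network is a nonempty parallel composition of at most one edge and a multiset of networks counted by $U$. It is symmetric when this multiset is invariant under reversal. This proves (1).

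The series $\mathcal B$ counts blocks with decorated vertices, and $\mathcal B'$ counts those with one distinguished undecorated vertex. Apply the dissymmetry theorem to the RMT-tree for $\mathcal B$. For $\mathcal B'$, apply it to the subtree of bricks containing the distinguished vertex, as in~\cite[Section 5.3]{CFKS}. The following terms are carried by two vertices, which we first take to be ordered and undecorated:
\begin{itemize}
\item the single edge, $y$;
\item multi-edge bricks, $P-yU-(U^2+U_2)/2$;
\item tree edges between bricks of different kinds, $-PU-SH$;
\item tree edges between two polyhedra, $(H^2+H_2)/2-H^2$.
\end{itemize}
They add up to $J$, and their reversible parts add up to $\bar J$. So they contribute $VJ$ to $\mathcal B'$ and $(V^2J+V_2\bar J)/2$ to $\mathcal B$. The remaining terms of (2) count rings of at least three non-series networks. They follow from Burnside's lemma for the dihedral groups and from $1/(1-VT)=1+VD$. Part (3) is the usual block decomposition.

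Finally, we have $V=z$ modulo $y$, and all network series are divisible by $y$. Suppose that $V$ and the network series are known modulo $y^i$. The system then gives, modulo $y^{i+1}$ and in this order, the series $H,\bar H,S,\bar S$, then $D,\bar D$, then $\mathcal B'$, and then $V$. Hence it determines all the series.
\end{proof}

\subsection{Complexity}
\begin{theorem}\label{thm:poly}
The numbers of polyhedra, of unlabelled connected planar graphs and of unlabelled planar graphs with $n$ vertices and $e$ edges can be computed exactly in time polynomial in $n$.
\end{theorem}

\begin{proof}
We may assume that $e\leq3n$. Then only $O(n)$ summands of Theorem~\ref{thm:main} matter. Each is a monomial substitution into one of finitely many fixed series in a bounded number of variables, and these series are needed only to degree $O(n)$.

View $p,q,\chi,\alpha,\beta,\lambda$ as series in $xw,w,u,v,wg$. They solve rational systems over $\mathbb Z$ whose denominators equal $1$, and whose Jacobians equal $\pm1$, at the base point. So their coefficients are integers that can be found degree by degree. By the analytic implicit function theorem, the coefficients we need have $O(n)$ bits. A bounded number of rational operations and logarithms then gives each summand. Thus the relevant part of $W$ has polynomially many monomials and is computed in polynomial time. This settles the case of polyhedra.

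For planar graphs, run the iteration in the proof of Theorem~\ref{thm:planar} for $3n$ rounds. Each round uses polynomially many operations on bivariate polynomials of degree $O(n)$. Its outputs count graphs with $O(n)$ vertices and edges, so their bit-size remains polynomial.
\end{proof}

\end{document}
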